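\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\eps{\epsilon}\def\al{\alpha}\def\p{\partial}\def\la{\langle}\def\ra{\rangle}
\def\les{\lesssim}\def\ov{\overline}\def\sgn{\operatorname{sgn}}\def\dv{\operatorname{div}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cQ{\mathcal Q}
\def\sA{\mathsf A}\def\sR{\mathsf R}\def\sS{\mathsf S}\def\sN{\mathsf N}\def\vs{\varsigma}

\begin{document}
\title[Sharp threshold for 2D MHD]{The sharp Sobolev stability threshold of Couette flow in a uniform magnetic field for the 2D MHD system}
\author{Claude}
\date{Autonomous unpublished manuscript}
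\maketitle

\begin{abstract}
We study the incompressible MHD equations on $\mathbb T\times\mathbb R$, with viscosity and resistivity both equal to $\nu$, near Couette flow in any non-zero uniform horizontal magnetic field. We show that the threshold exponent in Sobolev spaces of high order is exactly $\frac16$. The best exponent known before was $\frac13$. Specifically,
\begin{enumerate}
\item perturbations of size $c_0\nu^{1/6}$ undergo enhanced dissipation and inviscid damping at the linear rates;
\item this holds although their vorticity and current can reach the size $\nu^{-1/6}$;
\item in every Sobolev space there are perturbations of size $C\nu^{1/6}|\log\nu|^{3/2}$ for which inviscid damping fails.
\end{enumerate}
The failure is caused by a dissipative instability of two Alfv\'en waves travelling in opposite directions.
\end{abstract}
\setcounter{tocdepth}{1}
{\small\tableofcontents}

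\section{Introduction}
We are concerned with the following system on $\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\nu>0$ is small:
\begin{equation}\label{MHD}
\begin{cases}
\p_tU+U\cdot\nabla U-B\cdot\nabla B+\nabla P=\nu\Delta U,\\
\p_tB+U\cdot\nabla B-B\cdot\nabla U=\nu\Delta B,\\
\dv U=\dv B=0.
\end{cases}
\end{equation}
It has the equilibrium $U=(y,0)$, $B=(\al,0)$.

Does the magnetic field make Couette flow more stable? For the inviscid resistive system, Zhao and Zi \cite{ZZ} proved asymptotic stability in a strong field, and found that the field reduces the transient growth of the current. Nevertheless, the vorticity and current of a perturbation of size $\eps$ still grow like $\eps t$ until dissipation acts, at $t\sim\nu^{-1/3}$. The available global results for \eqref{MHD} assume $\eps\nu^{-1/3}\ll1$, which keeps this vorticity below that of the background. Hence none of them gives a better exponent than the $\frac13$ known for the Navier--Stokes equations. We show that the field does give a better exponent, and we determine it.

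Write $U=(y,0)+u$ and $B=(\al,0)+b$, with $b=\nabla^\perp\phi=(-\p_y\phi,\p_x\phi)$. Then $\dv u=0$ and
\begin{equation}\label{pert}
\begin{cases}
\p_tu+y\p_xu+u^2e_1-\al\p_xb-\nu\Delta u+\nabla P=b\cdot\nabla b-u\cdot\nabla u,\\
\p_t\phi+y\p_x\phi-\al u^2-\nu\Delta\phi=-u\cdot\nabla\phi .
\end{cases}
\end{equation}
Put $\omega=\operatorname{curl}u$, $j=\operatorname{curl}b$ and $Y^n=H^n\times H^{n+1}$. The usual two-dimensional energy argument \cite{ST} gives a unique global solution for all data in $Y^0$. We prove two theorems.

\begin{thm}\label{thm1}
Let $\al\ne0$. There are $N\in\mathbb N$ and $\nu_0,c_0,c,C>0$, depending only on $\al$, with the following property. If $0<\nu\le\nu_0$ and
\begin{equation}
\eps:=\|(u_{\rm in},\phi_{\rm in})\|_{Y^N}\le c_0\nu^{\frac16},
\end{equation}
then the solution of \eqref{pert} obeys these bounds.
\begin{itemize}
\item (Stability and decay) For all $t\ge0$,
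\begin{gather}
\label{stab}\|(u,b)(t)\|_{L^2}\le C\eps,\\
\label{decay}\|(u,b)_{\ne}(t)\|_{L^2}+\la t\ra\|(u^2,b^2)(t)\|_{L^2}\le C\eps e^{-c\nu^{1/3}t}.
\end{gather}
\item (Amplification) If $(\cdot)_1$ denotes the first Fourier coefficient in $x$, then
\begin{equation}\label{amp}
\sup_{t\ge0}\|(\omega,j)(t)\|_{L^2}\ge\nu^{-\frac13}\big(c\|(u_{\rm in},b_{\rm in})_1\|_{L^2}-\nu^c\eps\big).
\end{equation}
\end{itemize}
\end{thm}

\begin{thm}\label{thm2}
Let $\al\neq0$, $N\in\mathbb N$ and $\kappa>0$. There is $C>0$ such that, for all sufficiently small $\nu$, one can find smooth data with
\[
\|(u_{\rm in},\phi_{\rm in})\|_{Y^N}\le C\nu^{\frac16}|\log\nu|^{\frac32}
\]
and a time $t_1\in[\frac12\nu^{-1/3},\nu^{-1/3}]$ at which
\begin{equation}\label{fail}
\|(u^2,b^2)(t_1)\|_{L^2}\ge\nu^{\frac16+\kappa}.
\end{equation}
\end{thm}

We add three comments.

\begin{rem}
For the data of Theorem \ref{thm2}, the estimate \eqref{decay} would give $O(\nu^{1/2}|\log\nu|^{3/2})$ at time $t_1$. Thus \eqref{fail} says that almost all of the damping has been undone. For large $N$, the infimum of the exponents $\gamma$ for which \eqref{stab} and \eqref{decay} hold uniformly on the ball of radius $\nu^\gamma$ in $Y^N$ is therefore $\frac16$. This is the sense in which the threshold is sharp. We do not claim that \eqref{stab} fails.
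\end{rem}

\begin{rem}
By \eqref{amp}, Theorem \ref{thm1} includes solutions whose vorticity reaches $c\nu^{-1/6}$, while the background has vorticity $-1$. These solutions remain stable far beyond $t\sim\eps^{-1}$, the time at which a breakdown was expected in \cite{Kn-ideal}.
\end{rem}

\begin{rem}
The field need not be strong, and the horizontal means need not vanish. Using $\phi_{\rm in}\in H^{N+1}$ rather than $b_{\rm in}\in H^N$ restricts only the low frequencies of the mean of $b^1_{\rm in}$. We do not optimize $N$, and we do not treat unequal viscosity and resistivity.
\end{rem}

\subsection{Known results and the stabilizing mechanism}
\subsubsection{Couette flow without a magnetic field}
For the Euler equations, nonlinear inviscid damping holds in Gevrey classes of index below $2$ \cite{BM}, and echoes obstruct it at lower regularity \cite{DM}. For the Navier--Stokes equations, Gevrey perturbations may have size independent of $\nu$ \cite{BMV}. In Sobolev spaces, the exponent $\frac12$ of \cite{BVW} was lowered to $\frac13$ in \cite{MZ,WeiZ}. See \cite{BGM} for the formulation of the threshold problem.

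\subsubsection{Couette flow in a uniform magnetic field}
Liss \cite{Liss} used Alfv\'en oscillations to weaken the lift-up effect in three dimensions. In two dimensions, after \cite{ZZ}, Sobolev thresholds were obtained in \cite{CZ,Dol,Kn-nr,WaZ}. For equal coefficients, the exponent is $\frac23$ in Dolce \cite{Dol} and $\frac12$ in Wang--Zhang \cite{WaZ}. The results closest to ours are those of Knobel \cite{Kn-echo}, with exponent $\frac13+$, and of Wu, Yu and Zhu \cite{WYZ}, with exponent $\frac13$. The latter paper allows unequal coefficients under a lower bound on $|\al|$, and it also bounds Sobolev norms of the profile. For the ideal system, Gevrey stability up to $t\sim\eps^{-1}$ is proved in \cite{Kn-ideal}.

We know of no earlier lower bound for the exponent of \eqref{pert}. A sharp threshold for a sheared field without flow is obtained in \cite{MZ2}. Non-ideal instabilities of steady periodic shear flows in a uniform field are studied in \cite{FCG,FFMP}.

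\subsection{Ideas of the proof}
The terms of size $\eps t$ in the linearization come from vertical displacements of thin layers. They disappear if the magnetic flux is used as the vertical coordinate. Such coordinates are classical in plasma physics. At the linear level they amount to Alinhac's good unknown \cite{Al}, and to the cancellation that Liu, Xie and Yang \cite{LXY} found in MHD boundary layers.

In these coordinates the ideal part of \eqref{MHD} is Hamiltonian with a constant Poisson operator. In place of the energy, we estimate a version of the wave action \cite{BG}, that is, energy divided by frequency. With an exact symmetrizer and one correction, it grows at the rate $O(\eps^2)$ at all frequencies. Corrections based on Alfv\'en oscillations also appear in \cite{Liss,ZZ,Dol,WYZ}, and our arctangent multipliers are variants of those in \cite{BGM,BVW}. The condition $\eps^2\nu^{-1/3}\les1$ is the threshold.

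This estimate shows that sufficiently accurate approximate solutions stay close to true ones. We construct approximate solutions from a reduced system for two waves $f^\pm$ and two mean speeds $\mu^\pm$:
\begin{equation}\label{model}
\p_tf^\pm+(s\mp\al+\mu^\mp)\p_xf^\pm=\nu\p_s^2f^\pm,\qquad
\p_t\mu^\pm=\nu\p_s^2\Big(\mu^\pm\pm\frac{1}{2\al}\ov{(f^\pm)^2}\Big).
\end{equation}
Here $s$ labels the field lines and the bar is the horizontal mean.

System \eqref{model} contains a feedback loop. Modulating the phase of one wave changes its damping by phase mixing \cite{HP}, and hence its amplitude. This changes the speed, and hence the phase, of the other wave. The loop amplifies modulations of wavelength $\nu^{1/3}$ by a factor $\exp(c(\eps^2\nu^{-1/3})^{1/3})$, and the shear then unmixes one of the amplified sidebands. We follow the growth in analytic norms of decreasing radius, as in M\'etivier \cite{Me}. Approximate solutions of high order are used in the spirit of Grenier \cite{Gr}.

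\subsection{Notations and conventions}
By the symmetry $B\mapsto-B$ we take $\al>0$. We always assume that $\nu$ is small. Constants may depend on $\al$ but not on $\nu$, and $o(\cdot)$ refers to $\nu\to0$.
\begin{enumerate}
\item We set $T=\nu^{-1/3}$, $\eps_0=\nu^{1/6}=T^{-1/2}$ and $\ell=|\log\nu|$.
\item Horizontal Fourier coefficients are written $f_k$. We put $\bar f=f_0$ and $f_{\ne}=f-\bar f$.
\item The norm $|f|_n=\sum_k\la k\ra^n\|f_k\|_{L^2\cap L^\infty}$ is an algebra norm.
\item We write $\|f\|_*=\|\la k\ra^{-1/2}f\|_{L^2}$, identifying multipliers with their symbols.
\end{enumerate}

\section{Change of coordinates and the linearized dynamics}\label{sec2}
\subsection{Flux coordinates}
Suppose $|b^1|\le\al/2$. The level sets of $s=y-\phi/\al$ are the field lines, and they are graphs $y=s+h$. We use the independent variables $t$, $X=x-ts$ and $s$, with frequencies $(k,\eta)$ dual to $(X,s)$. For functions of these variables,
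\[
\nabla=(\p_1,\p_2)=(\p_X,\p_s-t\p_X),\qquad\Lambda=|\nabla|,
\]
and $\dv$, $\Delta$ and the Sobolev norms are formed with this gradient. Set
\[
\theta=\p_1h,\quad\tau=1+\p_2h,\quad
\sA=\begin{pmatrix}\tau&-\theta\\-\theta&(1+\theta^2)/\tau\end{pmatrix},\quad
\Theta=\p_1\theta-\p_2\frac{1+\theta^2}{\tau}.
\]
Then $\p_y=\tau^{-1}\p_2$, $\p_x=\p_1-\theta\p_y$ and $\tau\Delta_{x,y}=\dv\sA\nabla$. In particular,
\[
\tau\Delta_{x,y}s=-\Theta,\qquad B=\al\tau^{-1}(1,\theta),\qquad j=\al\Theta/\tau .
\]
For the velocity we use
\[
v=(U^1-s,U^2)=u+he_1,\qquad m=(v^1+\theta v^2,\tau v^2),\qquad\varpi=\p_1m_2-\p_2m_1 .
\]
The total vorticity is $\Omega=\omega-1=(\varpi-1)/\tau$. Incompressibility means that, for some $\psi$,
\begin{equation}\label{incomp}
\sA m-he_1=(\tau v^1-h,\ v^2-\theta v^1)=\nabla^\perp\psi .
\end{equation}

Let $D_t$ be the material derivative. Since $D_ts=\nu\Delta_{x,y}s$, we have $D_t=\p_t+v^1\p_1-\nu\tau^{-1}\Theta\p_2$. The identity $D_ty=v^2$ and the vorticity equation, multiplied by the Jacobian $\tau$, become
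\begin{equation}\label{hpi}
\begin{cases}
\p_th=\p_X\psi+\nu\Theta,\\
\p_t\varpi=\p_X\big(\al^2\Theta/\tau-(\varpi-1)v^1\big)+\nu\dv(\sA\nabla\Omega+\Omega\Theta e_2).
\end{cases}
\end{equation}

Define
\[
E(\nabla h,m)=\frac12m\cdot\sA m+\frac{\al^2}{2\tau}|\nabla h|^2,\qquad\cH_0(h,\varpi)=\int(E-hm_1).
\]
By \eqref{incomp}, this integral is stationary when a gradient is added to $m$. On non-zero modes we therefore have $-\delta\cH_0/\delta\varpi=\psi$ and
\begin{align*}
-\frac{\delta\cH_0}{\delta h}&=m_1+\frac{\al^2\Theta}{\tau}-\p_1(\tau v^1v^2)+\p_2\Big(\frac{(v^1)^2-(v^2)^2}2+\theta v^1v^2\Big)\\
&=\frac{\al^2\Theta}\tau-(\varpi-1)v^1 .
\end{align*}
The last step uses $\tau\p_1v^1-\theta\p_2v^1+\p_2v^2=\theta$, which is the divergence of \eqref{incomp}. So the ideal part of \eqref{hpi} is Hamiltonian.

\subsection{The good unknown}
Introduce the multipliers
\[
d=\p_2+|k|,\qquad r=|k|d^{-1},\qquad\sR=\nabla d^{-1}=(i\sgn(k)r,\ 1-r),
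\]
with $r=0$ at $k=0$. Then $|d|=\Lambda$, $|\sR|=1$, $|r|=|k|/\Lambda$ and $\p_tr=i\sgn(k)r^2$. On each mode $k\neq0$, $r$ and $r^*$ are convolutions in $s$ with kernels of $L^1$ norm one.

An \emph{$r$-multiplier} is a polynomial in $r,r^*$ without constant term, whose coefficients are bounded functions of $k$. Since $r^*=(2r^*-1)r$, every $r$-multiplier is $r$ times an operator that is bounded for $|\cdot|_n$.

Our unknown is
\[
V=(p,q),\qquad p=\sR_2^*m_1-\sR_1^*m_2,\qquad q=\al\,dh .
\]
Thus $\varpi=d^*p$. Conversely, \eqref{incomp} gives
\begin{equation}\label{recover}
\begin{gathered}
\nabla h=\al^{-1}\sR q,\qquad h_{\ne}=(\al|k|)^{-1}rq,\\
m=(\sR_2p,-\sR_1p)+\sR\sR^*\big(h_{\ne}e_1-(\sA-I)m\big).
\end{gathered}
\end{equation}
For small $V$, the last equation is solved by a Neumann series. Hence $m$, $\nabla h$ and $h_{\ne}$ are convergent power series in $V$, formed from products and $r$-multipliers, with bounds independent of $t$. The pair $(p,h)$ determines $(u,\phi)$.

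At $t=0$ and for $N\ge3$, the standard product and composition estimates apply to the map $(u,\phi)\mapsto(p,h)$ and to its inverse. On small balls of $Y^N$, both maps preserve the $Y^N$ norm up to a constant and are Lipschitz in $Y^0$.

Since $\p_td=-\p_X$, passing from $(h,\varpi)$ to $V$ adds $\int hp$ to the Hamiltonian. As $\bar p=\bar m_1$, we obtain the closed system
\begin{equation}\label{Veq}
\p_tV=\al\sigma\p_X\cH'(V)+\nu\big(-\sR^*(\sA\nabla\Omega+\Omega\Theta e_2),\ \al\,d\Theta\big),
\end{equation}
where $\cH'$ is the $L^2$ gradient and
\[
\cH=\int\big(E+h_{\ne}(p-m_1)\big),\qquad\sigma=-\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The remaining equation is $\p_t\bar h=\nu\bar\Theta$. The linear part of the last term in \eqref{Veq} is $\nu\Delta V$. On the components $V^\pm=p\mp q$, the matrix $\sigma$ acts as $\pm1$.

The \emph{hydrostatic part} of \eqref{Veq} is obtained by setting $r=0$ and, in the dissipative term, also $\p_1=|k|=0$. Then $\theta=0$, $\tau=1+q/\al$, $m=(p,0)$ and $\cH=\frac12\int(\tau p^2+q^2/\tau)$. The dissipative term becomes $\nu(\tau^{-2}\p_2^2p,\,-\al\p_2^2\tau^{-1})$. In terms of $z^\pm=p\mp q/\tau$, the hydrostatic system is
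\begin{equation}\label{hyd}
\p_tz^\pm+(\mp\al+z^\mp)\p_Xz^\pm=\nu\tau^{-2}\p_2^2z^\pm,\qquad 2\al/\tau=2\al+z^+-z^- .
\end{equation}

By stationarity, the cubic part $\cH_3$ of the full Hamiltonian is the cubic part of $\int E$, evaluated at the linear part of $m$. Therefore
\begin{equation}\label{cubic}
\cH_3=\frac1{4\al}\int V^+V^-(V^--V^+)+\sum\int(\mathsf m_1V^{\iota_1})(\mathsf m_2V^{\iota_2})(\mathsf m_3V^{\iota_3}).
\end{equation}
The sum is finite, each $\mathsf m_i$ is $1$ or an $r$-multiplier, and each term of the sum contains an $r$-multiplier.

\subsection{The linearized dynamics}
Let $g=|k|/(\al\Lambda^2)$. By \eqref{recover}, the quadratic part of $\cH$ is $\frac12\|p\|^2+\frac12\la(1-g^2)q,q\ra+\la gp,q\ra$. The ideal linear part of \eqref{Veq} is thus
\begin{equation}\label{lin}
\cA_0=\al\sigma\p_X+\cC,\qquad\cC V=-i\sgn(k)|r|^2V+\frac{i|r|^4}{\al k}(q,0),
\end{equation}
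with $\cC=0$ at $k=0$. For $k\ne0$ put
\[
Q_0=\exp\big(-C_0k^{-2}\arctan(t-\eta/k)\big)\operatorname{diag}\big(1,(1+g^2)^{-1}\big).
\]
Along $\p_tV=\cA_0V$, the derivative of $|\hat p|^2+(1+g^2)^{-1}|\hat q|^2$ is at most
\[
C(|k|g^4+g|\p_tg|)|\hat V|^2\le C\Lambda^{-2}|\hat V|^2 .
\]
The logarithmic derivative of the exponential is $-C_0\Lambda^{-2}$. We fix $C_0$ so large that
\begin{equation}\label{Q0}
\p_tQ_0+Q_0\cA_0+\cA_0^*Q_0\le-\Lambda^{-2}Q_0 .
\end{equation}
Clearly $Q_0\approx I$. Interpolating the exponential linearly between the values $\pm\frac\pi2$ of the arctangent gives
\begin{equation}\label{Q0N}
Q_0=I+\sN+O(k^{-2}|r|),\qquad\sN=\mathsf n_k+\mathsf n_k'\arctan(t-\eta/k),
\end{equation}
with real scalars $\mathsf n_k,\mathsf n'_k=O(k^{-2})$. Finally, $\int_{\mathbb R}|r|^2dt=\pi$ for $k\ne0$. So the propagator of $\cA_0$ is a uniformly bounded multiplier in both time directions.

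\section{Outline of the proof}
\subsection{Hypotheses on the background}
The \emph{defect} of a path in an evolution equation is its time derivative minus the right-hand side. Let $(p_a,h_a)$ be a real path on an interval $I$, smooth in space, and continuous and piecewise $C^1$ in time. Let $\mathsf e$ be the supremum over $I$ of the $Y^{12}$ norm of its defect in the equations for $(p,h)$.

We call the path a \emph{background of amplitude} $a\in[\nu^{1/5},\nu^{1/7}]$ if $\mathsf e\le\nu$ and
\begin{gather}
\label{A1}|h_a|_{10}\le a,\qquad|\nabla^nV_a|_{10}\le aT^n\quad(0\le n\le8),\\
\label{A2}|\bar V_a(t,s)-\bar V_a(t,s')|\le a|s-s'|+a^2,\\
\label{A3}\int_I|rV_a|_{10}\,dt\le1 .
\end{gather}
Its Eulerian form is $(u_a,\phi_a)$. For a solution of \eqref{pert} we write $w=(u-u_a,\phi-\phi_a)$.

\begin{lem}\label{lemK}
Let $\cK$ be the differential of $(u,\phi)\mapsto(p,h)$ at a state satisfying \eqref{A1}. The following maps have norm at most $\nu^{-C}$: $\cK$ on $Y^n$ for $-1\le n\le4$; $\cK^{-1}$ on $Y^n$ for $0\le n\le4$; and the second differential, from $Y^0\times Y^4$ to $Y^{-1}$.
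\end{lem}
\begin{proof}
Denote variations by primes. Differentiating $\al h=\phi(x,s+h)$ and the definition of $v$ gives
\[
h'=\phi'/B^1,\qquad v'=u'+h'\p_yU,\qquad m'=(v'^1+\theta v'^2,\tau v'^2)+v^2\nabla h' .
\]
The coefficients and the coordinate change have derivatives bounded by powers of $T$, and $\tau\approx1$. This proves the first claim. A second variation puts at most one more derivative on each argument, which proves the third. For $\cK^{-1}$, differentiate \eqref{recover} and sum the Neumann series in the norm $\|(\Lambda+T)^n\cdot\|_{L^2}$.
\end{proof}

The next two propositions are proved in Section \ref{sec4}.

\begin{prop}\label{P1}
Consider a background of amplitude $a$ on $[0,t_1]$, where $t_1\le\nu^{-1}$. For a suitable constant $C$, set
\[
\mathsf G=\nu^{-C}\exp\big(C(a^2+T^{-1})t_1\big),\qquad\mathsf d=\|w(0)\|_{Y^0}+\mathsf e .
\]
If $\mathsf d\le\mathsf G^{-3}$, then $\|w\|_{L^\infty Y^0}+\|w\|_{L^2Y^1}\le\mathsf G\mathsf d$.
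\end{prop}

\begin{prop}\label{P2}
There are $c_1,c,C_1>0$ with the following property. Consider an $X$-independent background on $[t_1,\infty)$ with amplitude $c_1\eps_0$, with $\mathsf e=0$, and with $\|\p_sV_a\|_{L^\infty}\le c_1$. If $\|w(t_1)\|_{Y^0}\le\nu^{C_1}$, then for $t\ge t_1$
\[
\|\bar w(t)\|_{Y^0}+e^{c(t-t_1)/T}\|w_{\ne}(t)\|_{Y^0}\le\nu^{-C_1}\|w(t_1)\|_{Y^0}.
\]
\end{prop}

The backgrounds are constructed in Sections \ref{sec5}--\ref{sec7}.

\begin{prop}\label{P3}
Given $K,M\ge1$, there is $N$ with the following property. If $\eps=\|(u_{\rm in},\phi_{\rm in})\|_{Y^N}\le\eps_0$ and $t_1=K\ell T$, there is a background on $[0,t_1]$ of amplitude $C\eps+o(\eps_0)$ such that:
\begin{enumerate}
\item[(a)] $\|w(0)\|_{Y^0}+\mathsf e\le\nu^M\eps$;
\item[(b)] $(u_a,b_a)$ satisfies \eqref{stab}, and \eqref{decay} with $c=1$; moreover $\|(\omega_a,j_a)(t)\|_{L^2}$ obeys the lower bound in \eqref{amp} for all $t\in[T/2,T]$;
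\item[(c)] $\|V_{a,\ne}(t_1)\|_{L^2}\les\nu^K\eps$ and $\|\p_s\bar V_a(t_1)\|_{L^\infty}=o(1)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{P4}
Let $N\ge3$, $0<\kappa\le\frac1{100}$ and $t_1=T-\nu^{-\kappa}$. There is a background on $[0,t_1]$ of amplitude $C\eps_0\ell^{3/2}$, with $\mathsf e\le\exp(-\nu^{-c})$, such that
\[
\|(u_a,\phi_a)(0)\|_{Y^N}\le C\eps_0\ell^{3/2},\qquad\|(u_a^2,b_a^2)(t_1)\|_{L^2}\ge2\eps_0\nu^{3\kappa}.
\]
\end{prop}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm1}]
We choose $K,M,N,c_0,\nu_0$ in this order. Take the background of Proposition \ref{P3}. For small $c_0$ its amplitude is at most $\eps_0$, so $\mathsf G\le\nu^{-C(K+1)}$. If $M$ is large, Proposition \ref{P1} gives $\|w\|_{L^\infty Y^0\cap L^2Y^1}\le\nu^{K+1}\eps$ on $[0,t_1]$. Since $e^{-t_1/T}=\nu^K$, this proves \eqref{amp}, and it proves \eqref{stab} and \eqref{decay} for $t\le t_1$.

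At $t_1$, replace $(p_a,h_a)$ by its mean. The segment joining the two states satisfies \eqref{A1}. By Lemma \ref{lemK}, the new difference obeys $\|w(t_1)\|_{Y^0}\le\nu^{K-C}\eps$, with $C$ independent of $K$. Continue the Eulerian form of the new state by the heat equation. This is an exact solution of \eqref{pert}.

For $X$-independent states we have $\phi=\al h$, $u^1=p-h$ and $b^1=-q/\tau$ at $y=s+h(s)$. So \eqref{A1}, \eqref{A2} and the bound on $\p_sV_a$ are equivalent, up to constants, to the same bounds on $\phi$ and $(u^1,b^1)$. The heat flow preserves those bounds, and \eqref{A3} is trivial. Hence Proposition \ref{P2} applies if $c_0$ is small and $K$ is large. For $t\ge t_1$ it gives $\|\bar w\|_{Y^0}\le\nu\eps$ and $\|w_{\ne}\|_{Y^0}\le\nu\eps e^{-ct/T}$. The background now has no non-zero modes and no vertical components, so the theorem follows after decreasing $c$.
\end{proof}

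\begin{proof}[Proof of Theorem \ref{thm2}]
Take the initial value of the background in Proposition \ref{P4} as data. Then $\mathsf G\le e^{C\ell^3}$ and $\mathsf d\le\exp(-\nu^{-c})$. By Proposition \ref{P1}, $\|w(t_1)\|_{Y^0}\le\nu$. Since $\kappa$ can be taken arbitrarily small, \eqref{fail} follows.
\end{proof}

\section{Main energy estimates}\label{sec4}
Fix a background, and put $\Upsilon(t)=a^2+|rV_a|_{10}$. The linearization of \eqref{Veq}, with a source $\mathsf F$, is
\begin{equation}\label{Weq}
\p_tW=\cA_0W+\al\sigma\p_XSW+\nu\Delta W+\cD W+\mathsf F .
\end{equation}
Here $S=\cH''(V_a)-\cH''(0)$ is self-adjoint, and $\cD$ comes from the nonlinear dissipative terms. By \eqref{Veq}, \eqref{lin} and \eqref{A1},
\begin{equation}\label{bgwave}
|\p_tV_a-\al\sigma\p_XV_a|_9\les\Upsilon .
\end{equation}

Let $A_{kk'}$ be the part of an operator $A$ that maps mode $k'$ to mode $k$, and let $l=k-k'$. We write $A=\cO(\beta_k)$ if
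\[
\sum_l\la l\ra\sup_{k-k'=l}\beta_k^{-1}\|A_{kk'}\|_{L^2\to L^2}\les1 .
\]
The operators below are built from multipliers and from multiplication by functions controlled in $|\cdot|_9$. Extra factors up to $\la l\ra^5$ are therefore harmless.

The power series for $\cH$ gives $S,\p_tS=\cO(a)$ and $[\nabla,S]=\cO(aT)$. Let $S_1$ consist of those terms of $\cH_3''(V_a)$ in which no $r$-multiplier acts on $V_a$. The other terms of $S$ are at least quadratic in $V_a$, or contain $rV_a$. By \eqref{bgwave},
\begin{equation}\label{S2}
S-S_1=\cO(\Upsilon),\qquad\p_t(S-S_1)=\cO(\Upsilon).
\end{equation}

\subsection{The wave action}
In this subsection all operators are compressed to the non-zero modes. Set
\[
\cA=\cA_0+\al\sigma\p_XS,\qquad\mathfrak DA=\p_tA+A\cA+\cA^*A .
\]

\begin{prop}\label{action}
There is a self-adjoint operator $Q=|k|^{-1}Q_0+Q'$, with $Q'=\cO(a/|k|)$ and $[\nabla,Q']=\cO(aT/|k|)$, such that
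\[
\la\mathfrak DQ\,W,W\ra\le C\Upsilon\|W\|_*^2 .
\]
\end{prop}

\begin{proof}
Call an operator \emph{acceptable} if its quadratic form is bounded by
\[
C\Upsilon\|W\|_*^2+Ca\|\Lambda^{-1}W\|_*\|W\|_* .
\]
Operators of class $\cO(\Upsilon/|k|)$ are acceptable. So is an operator of class $\cO(ak^{-2})$ multiplied on either side by a multiplier of size $O(|r|)$, since $|r|/|k|=\Lambda^{-1}$.

\emph{Step 1: a symmetrizer.} Put $H=I+S$ and
\[
G=\tfrac32H-\tfrac12H\sigma H\sigma H,\qquad Q_1=\tfrac12\big(|k|^{-1}G+G|k|^{-1}\big)+|k|^{-1}(Q_0-I).
\]
Then
\begin{equation}\label{sym}
G\sigma H=H\sigma G,\qquad G=I+\tfrac12(S-\sigma S\sigma)+\cO(a^2).
\end{equation}

Consider the terms of $\mathfrak DQ_1$ formed from the first summand of $Q_1$ and the part $\al\sigma\p_XH$ of $\cA$. Expand them in powers of $S$. Each is a product of factors $S$ and $\sigma$, with one factor $k$ and one factor $|k|^{-1}$ inserted. Let $k_1,k_2$ be the frequencies at these two places, let $k$ be the output frequency, and let $L$ be the sum of the absolute values of the frequency jumps. Then
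\[
\big|k_1/|k_2|-\sgn k\big|\les\la L\ra^2/|k| .
\]
If $k_1/|k_2|$ is replaced by $\sgn k$, the terms of each degree in $S$ cancel by \eqref{sym}. Hence the terms of degree at least two are acceptable, and so are the linear terms containing $S-S_1$.

In the rest of $\mathfrak DQ_1$, such terms are acceptable directly, because $\cC$ is bounded and $Q_0-I=O(k^{-2})$. Products of $S_1$ with the remainder in \eqref{Q0N}, or with the second term of $\cC$, are also acceptable. Thus, modulo acceptable operators,
\begin{equation}\label{DQ1}
\mathfrak DQ_1=|k|^{-1}(\p_tQ_0+Q_0\cA_0+\cA_0^*Q_0)+\mathsf E,
\end{equation}
where $\mathsf E$ is linear in $S_1$. We compute it next.

\emph{Step 2: the linear terms.} The block of $S_1$ from the component $(k',\iota')$ to $(k,\iota)$, where $\iota,\iota'=\pm$, is a finite sum of operators
\[
\sS=\mathsf m\,(V_a^{\iota''})_l\,\mathsf m' .
\]
Here $\mathsf m,\mathsf m'$ are constants or $r$-multipliers. Define the phase
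\[
\Phi=\iota k-\iota'k'-\iota''l .
\]
Let $\sS^\sharp$ be the result of differentiating only $\mathsf m,\mathsf m'$ in time, plus $[\sS,-i\sgn(k)|r|^2]$. By \eqref{bgwave}, the contribution of $\sS$ to $\mathsf E$ can be taken to be
\begin{align*}
\mathsf E(\sS)={}&\mathbf 1_{\iota\ne\iota'}\frac12\Big(\frac1{|k|}+\frac1{|k'|}\Big)\big(-i\al\Phi\sS+\sS^\sharp\big)\\
&+i\al\big(\iota\sgn(k)(1+\sN)\sS-\iota'\sgn(k')\sS(1+\sN)\big).
\end{align*}
If $\iota\ne\iota'$, then $\Phi\in\{2\iota k,2\iota k'\}$, and
\[
\frac\Phi2\Big(\frac1{|k|}+\frac1{|k'|}\Big)-\iota(\sgn k+\sgn k')=O\big(\la l\ra^2/|k|\big).
\]
In this case $\mathsf E(\sS)=\cO(a/|k|)$. If $\iota=\iota'$, then $\Phi=(\iota-\iota'')l$. In this case $\mathsf E(\sS)=\cO(ak^{-2})$, since $|\sgn k-\sgn k'|\le2l^2/k^2$.

\emph{Step 3: resonant terms.} The phase vanishes in only two situations.

The first is $\iota=\iota'=\iota''$. The first integral in \eqref{cubic} has no term $(V^\pm)^3$, so $\mathsf m$ or $\mathsf m'$ is an $r$-multiplier. Hence $\mathsf E(\sS)$ is acceptable.

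The second is $\iota=\iota'$ and $l=0$. Then
\[
\mathsf E(\sS)=i\al\iota\sgn(k)\,\mathsf n_k'\,\mathsf m\,[\arctan(t-\eta/k),\bar V_a^{\iota''}]\,\mathsf m' .
\]
Mollify $\bar V_a$ at scale $a$. By \eqref{A2}, it is the sum of a function of size $O(a^2)$ and a function with derivative $O(a)$. The first part is acceptable. By Lemma \ref{lem-comm}, the form of the second part is bounded by $Ca\sum_k|k|^{-3}\|rW_k\|\|W_k\|$, which is also acceptable.

\emph{Step 4: non-resonant terms.} Define
\[
Q_2=\sum_{\Phi\ne0}\frac{\mathsf E(\sS)}{i\al\Phi}.
\]
Both cases of Step 2 give $Q_2=\cO(ak^{-2})$. In $\mathfrak DQ_2$, the free oscillations of $W$ and $V_a$ produce exactly $-\sum_{\Phi\neq0}\mathsf E(\sS)$. The error from \eqref{bgwave} and the products with $\al\sigma\p_XS$ are $\cO(\Upsilon/|k|)$. The products with $\cC$ and the time derivatives of the multipliers are $\cO(ak^{-2})$, with an outer factor $O(|r|)$. All these errors are acceptable.

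Let $Q$ be the self-adjoint part of $Q_1+Q_2$. By \eqref{Q0} and \eqref{DQ1},
\[
\la\mathfrak DQ\,W,W\ra\le-c\|\Lambda^{-1}W\|_*^2+Ca\|\Lambda^{-1}W\|_*\|W\|_*+C\Upsilon\|W\|_*^2 .
\]
Young's inequality gives the claim. The bounds on $Q'$ follow from its construction and \eqref{A1}.
\end{proof}

\subsection{Dissipation errors and the zero mode}
Each term of $\cD W$ contains the factor $\nu$, at least one factor $V_a$, and at most two derivatives. A derivative of the background costs $T$. If both derivatives fall on $W$, we integrate by parts once. This gives
\begin{equation}\label{Dest}
|\la\cD W,W'\ra|\les\nu a\|(\Lambda+T)W\|_*\|\la k\ra^{1/2}(\Lambda+T)W'\|_{L^2}.
\end{equation}

For a small constant $c_1$, define
\[
\cQ(W,W')=\la QW_{\ne},W'_{\ne}\ra+(c_1/a)^2\la\bar W,\bar W'\ra,\qquad\cQ(W)=\cQ(W,W).
\]
Then $\cQ(W)\approx\|W_{\ne}\|_*^2+(c_1/a)^2\|\bar W\|_{L^2}^2$. The large weight is possible because the ideal terms in \eqref{Weq} have no zero mode.

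The zero mode acts on the other modes through $\al\sigma\p_XS\bar W$, whose $L^2$ norm is $O(a)\|\bar W\|_{L^2}$. This contributes $O(a^2/c_1)\cQ(W)$ to $\frac d{dt}\cQ(W)$. The terms involving $\cD$ or $\nu Q'\Delta$ contribute at most $C\nu c_1\cQ((\Lambda+T)W)$, by \eqref{Dest} and the bounds on $Q'$. Since $\nu T^2=T^{-1}$, for small $c_1$ we obtain
\begin{equation}\label{energy}
\frac d{dt}\cQ(W)+c\nu\cQ(\Lambda W)\le C\Big(\frac{a^2}{c_1}+\frac{c_1}T+|rV_a|_{10}\Big)\cQ(W)+2\operatorname{Re}\cQ(\mathsf F,W).
\end{equation}
The constants $c,C$ here do not depend on $c_1$.

\subsection{Proof of Proposition \ref{P1}}
By Section \ref{sec2} and the chain rule, the defect of any path in flux coordinates is the image of its Eulerian defect under $\cK$. Linearize this identity at the background. We find that $(p',h')=\cK w$ solves the linearized flux equations with source
\[
\cK\mathcal Lw+\cK'(w,\mathsf g).
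\]
Here $\mathcal L$ is the linearization of \eqref{pert}, including $\p_t$; $\mathsf g$ is the Eulerian defect of the background; and $\cK'$ is the second differential. Ladyzhenskaya's inequality bounds the quadratic terms of \eqref{pert} in $Y^{-1}$ by $C\|w\|_{Y^0}\|w\|_{Y^1}$. By Lemma \ref{lemK}, both $\mathcal Lw$ and the source are bounded in $Y^{-1}$ by
\[
\nu^{-C}\big(\|w\|_{Y^0}\|w\|_{Y^1}+\mathsf e+\mathsf e\|w\|_{Y^0}\big).
\]

Apply \eqref{energy} to $W=(p',\al\,dh')$, using
\[
|\cQ(\mathsf F,W)|\le\nu^{-C}\|\mathsf F\|_{H^{-1}}\cQ((1+\Lambda)W)^{1/2}.
\]
By \eqref{A3} and Gronwall's inequality, we control $\|(1+\Lambda)W\|_*$ in $L^2_t$. This quantity dominates $\|W\|_{L^2}$. The linearization of $\p_t\bar h=\nu\bar\Theta$ then controls $\bar h'$ in $L^2_tL^2$, and Lemma \ref{lemK} controls $w$ in $L^2Y^0$.

The plain Eulerian energy inequality is
\begin{equation}\label{plain}
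\frac d{dt}\|w\|_{Y^0}^2+\nu\|w\|_{Y^1}^2\le\nu^{-C}\big(\|w\|_{Y^0}^2+\|\mathcal Lw\|_{Y^{-1}}^2\big).
\end{equation}
Let $Z$ be the norm of $w$ in $L^\infty Y^0\cap L^2Y^1$ on $[0,t]$. With a large constant in $\mathsf G$, we conclude that $Z\le\frac14\mathsf G(\mathsf d+\mathsf dZ+Z^2)$. A continuity argument finishes the proof. \qed

\subsection{Proof of Proposition \ref{P2}}
Now $\cK$ and the linearized equations preserve each mode $k$. For $k\ne0$ let $\mathsf M=\pi-\arctan((t-\eta/k)/T)$. Then
\[
\mathsf M\approx1,\qquad\p_t\mathsf M\le0,\qquad|\p_t\mathsf M|\le T^{-1},\qquad|\p_t\mathsf M|+\nu\Lambda^2\ge(2T)^{-1}.
\]
Apply \eqref{energy} to $\tilde W=\mathsf MW_{\ne}$. Three terms change.
\begin{itemize}
\item The operator $\cD$ becomes $\mathsf M\cD\mathsf M^{-1}$, which still satisfies \eqref{Dest}.
\item By Lemma \ref{lem-comm}, applied to each factor in the series for $S$, the operator $\p_X[\mathsf M,S]$ has norm $O(c_1/T)$.
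\item The source $(\p_t\mathsf M)W_{\neq}$ contributes at most $-c\||\p_t\mathsf M|^{1/2}\tilde W\|_*^2+CaT^{-1}\|\tilde W\|_*^2$.
\end{itemize}
Also $a^2/c_1=c_1/T$. We now fix $c_1$ small, and obtain
\[
\frac d{dt}\cQ(\tilde W)+c\nu\cQ(\Lambda\tilde W)+\frac cT\cQ(\tilde W)\le\nu^{-C}\|\mathsf F\|_{H^{-1}}^2 .
\]

Let $Z_1$ be the norm of $e^{c'(t-t_1)/T}w_{\ne}$ in $L^\infty Y^0\cap L^2Y^1$, with $c'$ small, and let $Z_0=\|\bar w\|_{L^\infty Y^0}$. We have $\|\bar f f'\|_{L^2}\les\|\bar f\|_{L^2}\|f'\|_{H^1}$. So the non-zero modes of the quadratic terms are bounded in $Y^{-1}$ by $C\|w\|_{Y^0}\|w_{\ne}\|_{Y^1}$. Using \eqref{plain} for $w_{\ne}$ as before,
\[
Z_1\le\nu^{-C}\big(\|w(t_1)\|_{Y^0}+(Z_0+Z_1)Z_1\big).
\]
The mean $\bar w$ solves a heat equation. Its source is the $y$-derivative of a quadratic expression in $w_{\ne}$, which has norm $O(Z_1^2)$ in $L^2Y^0$. Hence $Z_0\le\|w(t_1)\|_{Y^0}+C\nu^{-1/2}Z_1^2$. We conclude by continuity. \qed

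\section{The reduced system}\label{sec5}
Let $0<\kappa\le\frac1{100}$ and $t_0=\nu^{-\kappa}$. The number $\delta>0$ is chosen sufficiently small compared with $\kappa$.

\subsection{Analytic norms}
We allow functions to depend on an extra variable $\vartheta\in\mathbb T$, and replace $\p_2$ by $\p_s+T\p_\vartheta-t\p_X$ in all operators. Restriction to $\vartheta=Ts$ gives back the original equations. For $f=\sum f_{k,n}(s)e^{ikX+in\vartheta}$, define the algebra norm
\[
\|f\|_\beta=\sum_{k,n}e^{\beta|k|+(\beta+\lambda(t))|n|}\sup_{|s'|<\beta\rho(t)}\|f_{k,n}(\cdot+is')\|_{L^2\cap L^\infty},\qquad\tfrac1{10}\nu^\delta\le\beta\le\nu^\delta .
\]
We use it in three settings.
\begin{itemize}
\item[(I)] $0\le t\le t_0$, $\rho=1$, and $\lambda\ge0$ is constant.
\item[(S)] $t_0\le t\le K\ell T$, $\rho=t^{-2/3}$, and nothing depends on $\vartheta$.
\item[(U)] $t_0\le t\le T-t_0$, $\rho=1$, and $\lambda\ge0$ is nonincreasing.
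\end{itemize}

From now on, $\|\cdot\|$ without a subscript is this norm. The symbol $\preceq$ denotes an inequality up to a factor $C\nu^{-C\delta}$, in which the index $\beta$ on the left may be smaller by $C\nu^{2\delta}$. The constant in the exponent is absolute. We write $\tilde O$ for the corresponding order symbol.

Thus $\p_X$, $\p_\vartheta$, $\rho\p_s$ and $T^{-1}\p_2$ are $\tilde O(1)$. When $\rho=1$, so is every bounded multiplier, by Plancherel's theorem and Cauchy's estimate. The operators $r,r^*$ are contractions with no loss. Composition with $X\mapsto X+\chi$ costs only $\|\chi\|$ in the index, because $\|e^{ik\chi}f\|\le e^{|k|\|\chi\|}\|f\|$.

With $\zeta=|k|+i(nT-kt)$, we have for $k\neq0$
\begin{equation}\label{rexp}
r=\frac{|k|}\zeta-r\frac{\p_s}\zeta .
\end{equation}
In (S), $\p_s/\zeta=\tilde O(t^{-1/3})$. Three applications of \eqref{rexp} give $r=\tilde O(\gamma)$ with $\gamma(t)=1/t$. In (U), one application gives $r=\tilde O(|k|/|\zeta|)$ on each mode. Hence $r=\tilde O(\gamma)$ with
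\[
\gamma(t)=\sum_{k\ne0,\,n}e^{-\nu^{3\delta}(|k|+|n|)}\frac{|k|}{|\zeta|}.
\]
The same bounds hold for $r^*$. In both settings $\int\gamma\,dt\preceq1$. By \eqref{lin},
\begin{equation}\label{Csmall}
\cC=\tilde O(t^{-2})\ \text{ in (S)},\qquad\cC=\tilde O\big(\min(t,T-t)^{-2}\big)\ \text{ on $|k|=1$ in (U)}.
\end{equation}

\subsection{Waves and mean speeds}
Let $F=(f^+,f^-,\mu^+,\mu^-)$, where $\bar f^\pm=0$ and $\mu^\pm$ do not depend on $X$.

\begin{lem}\label{lem-red}
In the settings (S) and (U), on $\|F\|\le\nu^{-\delta}\eps_0$, there is a holomorphic change of unknowns $F\mapsto V$ that turns \eqref{Veq} into
\begin{equation}\label{red}
\begin{aligned}
\p_tf^\pm&=(\pm\al-\mu^\mp)\p_Xf^\pm+\nu\p_2^2f^\pm+(\cC f)^\pm+\cE_f^\pm,\\
\p_t\mu^\pm&=\nu\Big(1+\frac{\mu^+-\mu^-}\al\Big)\p_2^2\mu^\pm\pm\frac\nu{2\al}\p_2^2\ov{(f^\pm)^2}
+\frac1{2\al}\ov{f^-(\cC f)^--f^+(\cC f)^+}+\cE_\mu^\pm,
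\end{aligned}
\end{equation}
where
\[
\|\cE_f\|\preceq\eps_0(\gamma+T^{-1})\|f\|,\qquad\|\cE_\mu\|\preceq\eps_0^2(\gamma+T^{-1})\|F\| .
\]
It preserves real functions, and
\begin{equation}\label{near}
V^\pm_{\ne}=f^\pm+\tilde O(\eps_0\|f\|),\qquad\bar V^\pm=\mu^\pm+\tilde O(\eps_0\|F\|).
\end{equation}
Its inverse obeys the corresponding bounds. For real $F$ and real $s$,
\begin{equation}\label{mean}
|\bar V^\pm-\mu^\pm|\le C\|F\|_{L^\infty}^2+o(\eps_0^2).
\end{equation}
\end{lem}

\begin{proof}
In this proof $\tau=1+q/\al$ and $z^\pm=p\mp q/\tau$. Write the right-hand side of \eqref{Veq} as
\[
\cF_0+\cF_1+\cC V+\cF_2+\cF_3 .
\]
Here $\cF_0$ and $\cF_1$ are the ideal and dissipative parts of \eqref{hyd}.

The other ideal terms form $\cF_2$. They have mean zero, are at least quadratic, and contain an $r$-multiplier. So $\cF_2=\tilde O(\eps_0^2\gamma)$.

The other dissipative terms form $\cF_3$. Apart from $\nu\p_X^2V$, they are at least quadratic, and they contain an $r$-multiplier or at most one derivative $\p_2$. So $\cF_3=\tilde O(\eps_0^4(\gamma+T^{-1}))$.

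\emph{Step 1: linearizing $\cF_0$.} We use the classical characteristic parametrization of a linearly degenerate system. Define $z^\pm$ by
\begin{equation}\label{param}
z^\pm(X+\chi)=\mu^\pm+f^\pm(X),\qquad\chi=\frac{\p_X^{-1}(f^+-f^-)}{2\al+\mu^+-\mu^-}.
\end{equation}
The map $X+\chi$ is inverted by contraction in our norms. Conversely, given $z^\pm$, its inverse is $X+\p_X^{-1}\tau_{\ne}/\bar\tau$, and
\begin{equation}\label{mu}
\mu^\pm=\ov{\tau z^\pm}/\bar\tau,\qquad2\al/\bar\tau=2\al+\mu^+-\mu^- .
\end{equation}
So the change of unknowns is holomorphic in both directions, with linear part $V^\pm=\mu^\pm+f^\pm$.

Let $L_\pm=\p_t+(\pm\al+\mu^\pm)\p_X$. Suppose $\p_t\mu^\pm=0$ and $L_\mp f^\pm=0$. Then $L_\pm(X+\chi)=\pm\al+\mu^\pm+f^\pm$. Applying $L_\mp$ to \eqref{param} gives \eqref{hyd} with $\nu=0$. Thus $\cF_0$ is transformed exactly into the first term of \eqref{red}.

\emph{Step 2: the other terms.} A variation $V'$ produces the variations
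\begin{equation}\label{var}
f'^\pm=V'^\pm_{\ne}+\tilde O(\eps_0\|V'\|),\qquad
\bar\tau\mu'^\pm=\ov{\tau z'^\pm+(z^\pm-\mu^\pm)\tau'} .
\end{equation}
Since $\cF_1=\nu\p_2^2V+\tilde O(\eps_0^2/T)$, the first formula gives the equation for $f^\pm$, with error $\tilde O(\eps_0^2(\gamma+T^{-1}))$.

If $\bar V'=0$, the second formula reduces to
\[
\bar\tau\mu'^\pm=\frac1\al\ov{pq'+qp'}=\frac1{2\al}\ov{V^-V'^--V^+V'^+}.
\]
Hence $\cC V+\cF_2$ produces the third term in the equation for $\mu^\pm$, with error $\tilde O(\eps_0^3\gamma)$.

For $\cF_1$ we have $z'^\pm=\nu\tau^{-2}\p_2^2z^\pm$ and $\tau'=-\frac\nu{2\al}\p_2^2(z^+-z^-)$. Also
\begin{equation}\label{zbar}
\bar z^\pm=\mu^\pm+\ov{f^\pm\p_X\chi}=\mu^\pm+\frac1{2\al}\ov{f^\pm(f^+-f^-)}+\tilde O(\eps_0^3).
\end{equation}
Expanding \eqref{var} to second order gives
\[
\mu'^\pm=\nu\Big(1+\frac{\mu^+-\mu^-}\al\Big)\p_2^2\mu^\pm\pm\frac\nu{2\al}\p_2^2\ov{(f^\pm)^2}+\nu\cB^\pm(f^+,f^-)+\tilde O(\eps_0^3/T),
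\]
where
\[
2\al\cB^\pm(f^+,f^-)=\mp\p_2^2\ov{f^+f^-}+\ov{f^+\p_2^2f^--f^-\p_2^2f^+}.
\]

\emph{Step 3: removing $\cB^\pm$.} The equation for $f^\pm$ and an integration by parts in $X$ give
\[
\p_t\cB^\pm(\p_X^{-1}f^+,f^-)=2\al\cB^\pm(f^+,f^-)+\tilde O\big(T^2\eps_0^2(\eps_0+\gamma)\big).
\]
We take as the final unknown, again called $\mu^\pm$, the quantity
\begin{equation}\label{shift}
\mu^\pm-\frac\nu{2\al}\cB^\pm(\p_X^{-1}f^+,f^-).
\end{equation}
The shift is $\tilde O(\eps_0^2/T)$. We obtain \eqref{red} with $\cE_f=\tilde O(\eps_0^2(\gamma+T^{-1}))$ and $\cE_\mu=\tilde O(\eps_0^3(\gamma+T^{-1}))$.

All the error terms are holomorphic and vanish at $F=0$. Moreover $\cE_f$ and $V_{\ne}^\pm-f^\pm$ vanish when $f=0$. The Schwarz lemma now gives the stated bounds and \eqref{near}. Finally, \eqref{mean} follows from the first equality in \eqref{zbar}, the size of the shift, and $V^\pm=z^\pm+O(|z|^2)$.
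\end{proof}

\subsection{The iteration and the initial layer}\label{sec-it}
We solve equations of the form $\p_tx=\mathcal Lx+\mathcal N(x)$ approximately, by applying Lemma \ref{lem-it} to the Duhamel map. Each step loses $C\nu^{2\delta}$ in the index. We can therefore make $J\approx\nu^{-\delta}$ steps with total loss at most $\nu^\delta/4$. The last iterate has the prescribed data and has defect $\mathcal N(x_J)-\mathcal N(x_{J+1})$. For solutions of size $\eps$, this defect is \emph{negligible}: it is $O(\eps\exp(-\nu^{-\delta/2}))$ in every fixed Sobolev norm. Real data give real iterates.

First consider \eqref{Veq} in the setting (I), with data $V^\circ=\tilde O(\eps_0)$ at $t=0$ or at $t=t_0$. Let $V_{\rm lin}$ be the evolution of $V^\circ$ under $\cA_0$. The propagator of $\cA_0$ is $\tilde O(1)$. All other terms, including the dissipative ones, are $\tilde O(\eps_0\|V\|)$. Apply the iteration to $V-V_{\rm lin}$ on the ball of radius $\|V^\circ\|$. We get a path on $[0,t_0]$ with negligible defect and
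\begin{equation}\label{layer}
\|V-V_{\rm lin}\|\preceq\eps_0t_0\|V^\circ\| .
\end{equation}

We also need to recover $\bar h$. Suppose that $V$ has negligible defect and that $\bar q=\al\p_s\bar h$ at one time. Define $\bar h$ at other times by $\p_t\bar h=\nu\bar\Theta$. Then $\bar q-\al\p_s\bar h$ is the time integral of a component of the defect. Replacing $\bar q$ by $\al\p_s\bar h$ is a negligible change, and the resulting pair $(p,h)$ has negligible defect. In both applications $|\bar\Theta|_0\les\eps T$. So $\bar h$ changes by only $O(\eps\ell/T)$ in $L^2\cap L^\infty$.

\section{The background below the threshold}\label{sec6}
We prove Proposition \ref{P3}. Fix $\kappa=\frac1{100}$ and a small absolute $\delta$.

\subsection{Construction}
Restrict the data $(p,h)$ to the frequencies $|k|+|\eta|\le\nu^{-\delta}$. This changes the Eulerian data by $O(\nu^{\delta N}\eps)$ in $Y^0$, which is at most $\frac12\nu^M\eps$ for large $N$. The linear evolution of the truncated data satisfies $\|V_{\rm lin}\|+|V_{\rm lin}|_{20}\les\eps$. On $[0,t_0]$ we use \eqref{layer}.

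At $t_0$ we pass to $F$, still in the norm with $\rho=1$. This gives $\|F(t_0)\|+|F(t_0)|_{20}\les\eps$. For $t\ge t_0$ we work in (S). Put $\mu_*=\mu(t_0)$ and
\[
\mathsf U_k^\pm(t,t')=\exp\Big(ik(\pm\al-\mu_*^\mp)(t-t')-\tfrac13\nu k^2(t^3-t'^3)\Big),\qquad f_*=\mathsf U(t,t_0)f(t_0).
\]
The function $\mu_*$ is real on the real axis and analytic in a strip of width comparable to $\nu^\delta$. On $|\operatorname{Im}s|<\beta t^{-2/3}$ we therefore have $t|\operatorname{Im}\mu_*|\preceq\eps_0t^{1/3}$. This is smaller than $\nu^{2\delta}$, because $\eps_0T^{1/3}=\nu^{1/18}$. Hence
\begin{equation}\label{U}
|\mathsf U_k^\pm(t,t')|\le Ce^{\nu^{2\delta}|k|}e^{-(t-t')/T}.
\end{equation}

Seek $F=(f_*+\tilde f,\mu_*+\tilde\mu)$, with $\tilde F=(\tilde f,\tilde\mu)$ vanishing at $t_0$. Use the norm
\[
[\tilde F]=\sup_t\big(e^{t/T}\|\tilde f\|+\eps_0^{-1}\|\tilde\mu\|\big).
\]
As the linear part we take
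\[
\p_t\tilde f^\pm=(\pm\al-\mu_*^\mp)\p_X\tilde f^\pm+\nu t^2\p_X^2\tilde f^\pm-\tilde\mu^\mp\p_Xf_*^\pm,\qquad\p_t\tilde\mu=0 .
\]
By \eqref{U} and $T\eps\eps_0\le1$, its Duhamel operator is $\tilde O(1)$ from the weighted $L^1_t$ norm to $[\,\cdot\,]$. For $[\tilde F]\le\eps\nu^{\kappa/2}$, the remaining terms of \eqref{red} have the following weighted $L^1_t$ bounds, in the sense of $\preceq$:
\[
\begin{array}{ll}
\nu(\p_2^2-t^2\p_X^2)f:&\eps\nu T^{8/3}=\eps\nu^{1/9},\\[1mm]
\text{the terms with $\p_2^2$ in the equation for $\mu$}:&\eps\eps_0^{-1}\nu T^{7/3}=\eps\nu^{1/18},\\[1mm]
\text{the terms with $\cC$, by \eqref{Csmall}}:&\eps/t_0=\eps\nu^\kappa,\\[1mm]
\cE_f\text{ and }\cE_\mu:&\eps\eps_0,\\[1mm]
\tilde\mu\,\p_X\tilde f:&\eps_0^{-1}[\tilde F]^2\le\eps\nu^\kappa .
\end{array}
\]
The iteration yields a path with negligible defect and $[\tilde F]\preceq\eps\nu^\kappa$. Return to $V$ and recover $\bar h$ as in Section \ref{sec-it}. This defines $(p_a,h_a)$ and proves (a).

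\subsection{Estimates}
The gain $\nu^\kappa$ absorbs the losses $\nu^{-C\delta}$. On the real axis, \eqref{U} holds without the factor $e^{\nu^{2\delta}|k|}$. By \eqref{near} and \eqref{layer},
\begin{equation}\label{low}
\|\bar V_a\|\les\eps,\qquad\|V_{a,\ne}\|+|V_{a,\ne}|_{20}\les\eps e^{-t/T}.
\end{equation}
A derivative $\p_s$ costs $\tilde O(\la t\ra^{2/3})=o(T)$, and $t^ne^{-t/T}\les T^n$. This gives \eqref{A1}. Next, $\|\p_s\mu_*\|_{L^\infty}\les\eps$ and $\tilde\mu=o(\eps_0^2)$, so \eqref{mean} gives \eqref{A2}. Condition \eqref{A3} follows from $\int\gamma\preceq1$ and $\eps t_0=o(1)$. By \eqref{near}, $\p_s\bar V_a(t_1)=\tilde O(\eps_0+\eps_0^2T^{2/3})=o(1)$. This proves (c).

For $t\ge t_0$, the identity \eqref{rexp} gives
\[
\|rV_a\|_{L^2}\le t^{-1}\|V_{a,\ne}\|_{L^2}+\tilde O(t^{-4/3})\|V_{a,\ne}\|\les\eps\la t\ra^{-1}e^{-t/T}.
\]
For $t\le t_0$ the same bound follows from \eqref{layer} and $|r|\les\la\eta\ra/\la t\ra$.

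By \eqref{recover}, $\theta$ and the linear part of $m_2$ are $r$-multipliers applied to $V$. The nonlinear part of $m_2$ vanishes when $r=0$ and when $V_{\ne}=0$. So it is $\tilde O(\eps_0t^{-1}\|V_{a,\ne}\|)$ for $t\ge t_0$. For $t\le t_0$ it is $O(\eps^2)$. Since $u^2=m_2/\tau$ and $b^2=\al\theta/\tau$, the vertical components obey \eqref{decay}.

For the Eulerian non-zero modes, we use $\p_x=\p_X-\theta\tau^{-1}\p_2$:
\[
\|(u_a,b_a)_{\ne}\|_{L^2}\les\|\p_XV_a\|_{L^2}+\|\theta\|_{L^2}\|\p_2(u_a,b_a)\|_{L^\infty}\les\eps e^{-t/T}.
\]
Here the last factor is $\tilde O(\eps_0\la t\ra)$. The bound \eqref{stab} follows from \eqref{low} and the bound on $\bar h$.

Finally, $\tau\omega=d^*p+\p_2h$, and $\tau j=\al\Delta h+O(|\nabla h||\nabla^2h|)$. Hence
\[
\|\Lambda V_a\|_{L^2}\les\|(\omega_a,j_a)\|_{L^2}+\eps .
\]
For $t\in[T/2,T]$, the formula for $\mathsf U_1^\pm$ and the bounded invertibility of the propagator of $\cA_0$ give
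\[
\|\Lambda V_a\|_{L^2}\gtrsim t\|(V_a)_1\|_{L^2}-\|\p_s(V_a)_1\|_{L^2}\ge T\big(c\|(V_a)_1(0)\|_{L^2}-\nu^c\eps\big).
\]
The linear part of $(u,b)\mapsto V$ is an isomorphism on the mode $k=1$. This completes the proof of (b). \qed

\section{The background above the threshold}\label{sec7}
We prove Proposition \ref{P4}. Now $\delta$ also depends on $N$. Use the slow time $\vs=t/T$, and set
\[
\mathsf w(\vs)=\big(\vs e^{-2\vs^3/3}\big)^{1/3},\qquad\lambda(t)=\Gamma\int_{t/T}^1\mathsf w,\qquad\eps^2=\al\Gamma^3/T .
\]
Choose $\Gamma$ so that $\lambda(0)=(N+3)\log T$. Then $\Gamma\approx\ell$ and $\eps\approx\eps_0\ell^{3/2}$. We work in (U), with this $\lambda$.

\subsection{The linear instability}
Let $\varphi(s)=e^{-s^2}$ and $X_\pm=X\pm\al(t-t_0)$. The pair of waves $F_*$ is defined by
\[
f_*^\pm=\eps\varphi e^{-\vs^3/3}\cos X_\pm,\qquad\mu_*^\pm=0 .
\]
It solves the following part of \eqref{red}, where $\Pi$ projects onto $|k|\ge2$:
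\begin{equation}\label{frozen}
\begin{aligned}
\p_tf^\pm&=(\pm\al-\mu^\mp)\p_Xf^\pm+\nu(T\p_\vartheta-t\p_X)^2f^\pm+(\cC\Pi f)^\pm,\\
\p_t\mu^\pm&=T^{-1}\p_\vartheta^2\Big(\mu^\pm\pm\frac1{2\al}\ov{(f^\pm)^2}\Big).
\end{aligned}
\end{equation}
Linearize \eqref{frozen} at $F_*$. The modes $|k|\ge2$ decouple and evolve by a bounded multiplier. For the other modes write
\[
\tilde f^\pm=\eps e^{-\vs^3/3}(x_1^\pm\cos X_\pm+x_2^\pm\sin X_\pm),\qquad\tilde\mu^\pm=x_3^\pm/T .
\]
For each $s$, the coefficients of $e^{in\vartheta}$ solve the following system, in which a dot denotes $d/d\vs$:
\begin{equation}\label{ODE}
\begin{aligned}
\dot x_1^\pm&=-n^2x_1^\pm-2in\vs x_2^\pm,\\
\dot x_2^\pm&=-n^2x_2^\pm+2in\vs x_1^\pm+\varphi x_3^\mp,\\
\dot x_3^\pm&=-n^2x_3^\pm\mp\tfrac12n^2\Gamma^3e^{-2\vs^3/3}\varphi x_1^\pm .
\end{aligned}
\end{equation}

\begin{lem}\label{lem-ode}
Let $0\le\vs'\le\vs\le1$, and let $\Gamma$ be large.
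\begin{enumerate}
\item[(a)] If $\varphi\in\mathbb C$ and $|\varphi|\le1+\Gamma^{-1}$, the propagator of \eqref{ODE} from $\vs'$ to $\vs$ has norm at most $(\Gamma\la n\ra)^C\exp(|n|\Gamma\int_{\vs'}^\vs\mathsf w)$.
\item[(b)] Let $n=1$, $1-\Gamma^{-1}\le\varphi\le1$ and $\vs-\vs'\ge\frac12$. The solution with $x_1^\pm=x_2^\pm=0$ and $x_3^\pm=1$ at $\vs'$ satisfies
\[
\sum_\pm|x_1^\pm-ix_2^\pm|(\vs)\ge\Gamma^{-C}\exp\Big(\Gamma\int_{\vs'}^\vs\mathsf w\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The case $n=0$ is immediate. For $n\ne0$ put
\[
\vs_+=\vs+\Gamma^{-3},\quad\mathsf g=|n|\Gamma\big(\vs_+e^{-2\vs^3/3}\big)^{1/3},\quad
\mathsf a_2=\frac{2|n|\vs_+}{\mathsf g},\quad\mathsf a_3=\frac{\mathsf a_2}{\mathsf g}.
\]
Then $\frac12n^2\Gamma^3e^{-2\vs^3/3}\mathsf a_3=\mathsf g$ and $0\le\mathsf g-|n|\Gamma\mathsf w\le|n|$. Also $|\dot{\mathsf a}_i|\le C\mathsf a_i/\vs_+$. Hence $Z=\sum_\pm(|x_1^\pm|+\mathsf a_2|x_2^\pm|+\mathsf a_3|x_3^\pm|)$ satisfies
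\[
\dot Z\le\big(|n|\Gamma\mathsf w+C|n|-n^2+C/\vs_+\big)Z .
\]
This proves (a).

For (b), set
\[
\xi_1=x_1^+-ix_1^-,\qquad\xi_2=-i(x_2^+-ix_2^-),\qquad\xi_3=-i(x_3^--ix_3^+).
\]
These combinations solve a system with nonnegative off-diagonal coefficients:
\[
\dot\xi_1=-\xi_1+2\vs\xi_2,\qquad\dot\xi_2=-\xi_2+2\vs\xi_1+\varphi\xi_3,\qquad\dot\xi_3=-\xi_3+\tfrac12\Gamma^3e^{-2\vs^3/3}\varphi\xi_1 .
\]
After division by $-(1+i)$, the data are $(0,0,1)$. So each $e^\vs\xi_i$ is nonnegative and nondecreasing. The quantity $Z=\xi_1+\mathsf a_2\xi_2+\mathsf a_3\xi_3$ satisfies $\dot Z\ge(\Gamma\mathsf w-C/\vs_+)Z$. Moreover, the derivative of $e^\vs\xi_2$ is at least $\frac12e^\vs\xi_3$. Therefore
\[
(\xi_1+\xi_2)(\vs)\ge\Gamma^{-C}Z(\vs-\Gamma^{-1}).
\]
Before the division, $\xi_1+\xi_2=(x_1^+-ix_2^+)-i(x_1^--ix_2^-)$. This proves (b).
\end{proof}

\subsection{The nonlinear construction}
Use the norm $[\tilde F]=\sup_t(\|\tilde f\|+\eps_0^{-1}\|\tilde\mu\|)$. On our strips, $|\varphi|\le1+\Gamma^{-1}$. The decrease of $\lambda$ cancels the exponential in Lemma \ref{lem-ode}(a). So the linearized propagator of \eqref{frozen} is $\tilde O(1)$.

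Prescribe at $t_0$ the data
\[
\tilde f=0,\qquad\tilde\mu^+=\tilde\mu^-=T^{-1}\nu^{\kappa/2}e^{-\lambda(t_0)}\varphi(s)\cos\vartheta .
\]
Their linear evolution satisfies $[\tilde F_{\rm lin}]\preceq\eps_0\nu^{\kappa/2}$. For $F=F_*+\tilde F$ with $[\tilde F]\le\eps_0\nu^{\kappa/3}$, the remaining terms of \eqref{red} have these weighted $L^1_t$ bounds, in the sense of $\preceq$:
\[
\begin{array}{ll}
\text{dissipative terms containing $\p_s$}:&\eps_0/T,\\[1mm]
\text{the terms with $\cC$ on $|k|=1$, by \eqref{Csmall}}:&\eps_0\nu^\kappa,\\[1mm]
\cE_f\text{ and }\cE_\mu:&\eps_0^2,\\[1mm]
\text{terms quadratic in $\tilde F$}:&\eps_0^{-1}[\tilde F]^2\le\eps_0\nu^{2\kappa/3}.
\end{array}
\]
The last line includes the part $|k|\ge2$ of the term with $\cC$ in the equation for $\mu$, because $\Pi f_*=0$ and $\int\gamma\preceq1$. The iteration gives a path with negligible defect and
\begin{equation}\label{close}
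[\tilde F-\tilde F_{\rm lin}]\preceq\eps_0\nu^{2\kappa/3}.
\end{equation}

Return to $V$. At $t_0$ we have $V^\pm=f_*^\pm+\tilde O(\eps_0^2)$. Extend $V$ backward to $[0,t_0]$ by \eqref{layer}, with $\lambda=\lambda(t_0)$, and then set $\vartheta=Ts$.

At $t_0$ we also have $\ov{(\p_X^{-1}f^+)f^-}=0$, so the two shifts in \eqref{shift} are equal. By \eqref{mu}, $\bar q(t_0)=0$. We may therefore take $\bar h(t_0)=0$ and recover $\bar h$ as in Section \ref{sec-it}. This defines $(p_a,h_a)$.

For $t\ge t_0$, $V_a$ equals $f_*+\tilde O(\eps_0\nu^{\kappa/2})$. For $t\le t_0$, it equals the evolution of $f_*(t_0)$ under $\cA_0$, plus $\tilde O(\eps_0^2t_0)$. This gives \eqref{A1} with $a=C\eps$. For $t\ge t_0$, \eqref{mean} gives $|\bar V_a|\les\eps^2$. The same holds for $t\le t_0$, since only dissipation acts on the mean, and it changes the mean by $\tilde O(\eps_0t_0/T)$. So \eqref{A2} holds. Condition \eqref{A3} follows from $\int\gamma\preceq1$.

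\subsection{The initial and final states}
The evolution of $f_*(t_0)$ under $\cA_0$ has Gaussian decay in $\eta$. Its $H^{N+1}$ norm at $t=0$ is therefore $O(\eps)$. By the choice of $\Gamma$,
\[
\sup_n(1+T|n|)^{N+1}e^{-\lambda(t_0)|n|}\les1 .
\]
So the remainder has $H^{N+1}$ norm at most $C\nu^{-(N+C)\delta}\eps_0^2t_0$, which is $o(\eps_0)$ for small $\delta$. Together with the bound on $\bar h$, this gives $\|(u_a,\phi_a)(0)\|_{Y^N}\les\eps$.

Now let $t=t_1=T-t_0$, so that $\lambda(t_1)\le1$. The coefficient of $e^{iX+i\vartheta}$ in $\tilde f^\pm_{\rm lin}$ has modulus $\frac12\eps e^{-\vs^3/3}|x_1^\pm-ix_2^\pm|$. Apply Lemma \ref{lem-ode}(b) on $|s|\le\Gamma^{-1}$, and use \eqref{close} and \eqref{near}. We get
\[
\|V_{1,1}\|_{L^2}\ge\ell^{-C}\eps_0\nu^{\kappa/2}.
\]
On this mode $r=(\p_s+1+it_0)^{-1}$. Hence
\[
(1+t_0)\|rV_{1,1}\|_{L^2}\ge\|V_{1,1}\|_{L^2}-\|r\p_sV_{1,1}\|_{L^2},
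\]
and the last term is $\tilde O(\eps_0\nu^\kappa)$. The modes $(1,n)$ with $n\neq1$ contribute only $\tilde O(\eps_0/T)$ to $rV$. After restriction to $\vartheta=Ts$, we conclude that $\|rV_a(t_1)\|_{L^2}\ge\eps_0\nu^{2\kappa}$.

By \eqref{recover}, $\|rq\|_{L^2}=\al\|\theta\|_{L^2}$ and $\|rp\|_{L^2}\le\|m_2\|_{L^2}+\|\theta\|_{L^2}+C\eps^2$. Thus
\[
\eps_0\nu^{2\kappa}\les\|(u_a^2,b_a^2)(t_1)\|_{L^2}+\eps^2 .
\]
This proves Proposition \ref{P4}. \qed

\appendix
\section{Two elementary lemmas}
\begin{lem}\label{lem-comm}
Let $\mathsf x=x_0+i\p_s/L$ on $L^2(\mathbb R)$, where $x_0$ and $L\ne0$ are real. For a bounded Lipschitz function $f$,
\[
|\la[\arctan\mathsf x,f]W,W'\ra|\les|L|^{-1}\|\p_sf\|_{L^\infty}\|\la\mathsf x\ra^{-1/2}W\|_{L^2}\|\la\mathsf x\ra^{-1/2}W'\|_{L^2}.
\]
\end{lem}
\begin{proof}
We have $\arctan\mathsf x=\frac12\int_1^\infty\sum_\pm(\mathsf x\pm iy)^{-1}dy$ and
\[
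[(\mathsf x\pm iy)^{-1},f]=-iL^{-1}(\mathsf x\pm iy)^{-1}(\p_sf)(\mathsf x\pm iy)^{-1}.
\]
Apply the Cauchy--Schwarz inequality and $\int_1^\infty(\mathsf x^2+y^2)^{-1}dy\les\la\mathsf x\ra^{-1}$.
\end{proof}

\begin{lem}\label{lem-it}
Let $\mathcal X_0\subset\dots\subset\mathcal X_{J+1}$ be complex Banach spaces with nonincreasing norms. Suppose that, for each $n\le J$, $\Psi$ maps the ball of radius $R$ in $\mathcal X_n$ holomorphically into the ball of radius $R'\le R/3$ in $\mathcal X_{n+1}$. Then the iterates $x_0=0$, $x_{n+1}=\Psi(x_n)$ satisfy
\[
\|x_{n+1}\|_{\mathcal X_{n+1}}\le R',\qquad\|x_{n+1}-x_n\|_{\mathcal X_{n+1}}\le2^{-n}R' .
\]
\end{lem}
\begin{proof}
By Cauchy's estimate, on the ball of radius $R'$ the map $\Psi:\mathcal X_n\to\mathcal X_{n+1}$ has Lipschitz constant at most $R'/(R-R')\le\frac12$. Now use induction.
\end{proof}

\end{document}
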